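\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{Remark}[theorem]{Remark}

\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\ZZ{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cR{\mathcal{R}}
\def\eps{\varepsilon}
\def\dist{\operatorname{dist}}

\title[Non-transitive partially hyperbolic diffeomorphisms]{Twists along the center and non-transitive partially hyperbolic diffeomorphisms isotopic to Anosov}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a partially hyperbolic diffeomorphism with orientable one-dimensional center, whose domination exceeds a constant depending only on the dimension of the manifold. We prove that it can be deformed, through partially hyperbolic diffeomorphisms, into a structurally stable diffeomorphism with an attractor and a repeller. The condition on the domination always holds for large iterates.

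It follows that a partially hyperbolic diffeomorphism of $\TT^3$ isotopic to an Anosov automorphism need not be transitive, which answers a question of Potrie. We also find non-transitive absolutely partially hyperbolic diffeomorphisms of the unit tangent bundle of a hyperbolic surface over every mapping class of the surface. For pseudo-Anosov classes this answers a question of Bonatti, Gogolev, Hammerlindl and Potrie.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Can the isotopy class of a partially hyperbolic diffeomorphism force it to be transitive? This has been asked for the classes of Anosov automorphisms of $\TT^3$ \cite{P}, and for the classes induced by pseudo-Anosov maps on unit tangent bundles \cite{BGHP}. We give counterexamples in both settings. They come from one deformation result, which holds in every dimension and uses nothing about the topology of the manifold. We state it first, and then turn to the two applications.

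\subsection{Creating an attractor by a twist along the center}

Let $M$ be a closed connected manifold of dimension $d\geq 3$. Consider a $C^1$ diffeomorphism $G$ of $M$ with a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into non-zero bundles, where $\dim E^c=1$. Given a continuous Riemannian metric, we write
$$\mu^s(x)=\|DG|_{E^s(x)}\|,\quad \lambda(x)=\|DG|_{E^c(x)}\|,\quad \mu^u(x)=\|(DG|_{E^u(x)})^{-1}\|^{-1}.$$

\begin{definition}\label{d.strong}
Let $\kappa>1$. We say that $G$ is \emph{$\kappa$-strong} if, for some continuous Riemannian metric, the inequalities
$$\kappa\,\mu^s(x)\leq\min\{1,\lambda(y)\}\quad\text{and}\quad \kappa\,\max\{1,\lambda(y)\}\leq\mu^u(x)$$
hold whenever $x=y$. It is \emph{uniformly $\kappa$-strong} if they hold for all $x,y\in M$.
\end{definition}

In these terms, a diffeomorphism $g$ with such a splitting is \emph{partially hyperbolic} if some positive iterate is $\kappa$-strong for some $\kappa>1$. It is \emph{absolutely partially hyperbolic} if some positive iterate is uniformly $\kappa$-strong for some $\kappa>1$. In that case, for any given $\kappa$, all large iterates of $g$ are $\kappa$-strong (respectively, uniformly $\kappa$-strong). The center bundle is one-dimensional throughout the paper.

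A \emph{trapping region} of $f$ is an open set $U$ with $\emptyset\neq U\neq M$ and $f(\overline U)\subset U$. It defines the non-empty disjoint compact invariant sets
$$\cA=\bigcap_{n\geq 0}f^n(\overline U)\quad\text{and}\quad\cR=\bigcap_{n\geq0}f^{-n}(M\setminus U),$$
which we call its \emph{attractor} and its \emph{repeller}. We do not require them to be transitive. Every chain recurrent point belongs to $\cA\cup\cR$. Hence $f$ is neither chain recurrent nor transitive, and the same holds for all diffeomorphisms close to $f$.

\begin{mainthm}\label{t.main}
For every $d\geq3$ there is $\kappa_d>1$ with the following property. Let $G$ be a $\kappa_d$-strong diffeomorphism of a closed connected $d$-manifold, with orientable center bundle. Then there is a smooth isotopy $\{\Phi_t\}_{t\in[0,1]}$ with $\Phi_0=Id$, arbitrarily $C^0$-close to the identity, such that:
\begin{itemize}
\item every $\Phi_t\circ G$ is partially hyperbolic, and is absolutely partially hyperbolic if $G$ is uniformly $\kappa_d$-strong;
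\item $f=\Phi_1\circ G$ has a trapping region whose attractor and repeller are hyperbolic sets, of stable dimensions $\dim E^s+1$ and $\dim E^s$ respectively;
\item $f$ satisfies Axiom A and the strong transversality condition, so it is structurally stable.
\end{itemize}
\end{mainthm}

\begin{corollary}
Let $g$ be partially hyperbolic with orientable one-dimensional center. Then every large iterate of $g$ is joined, by a path of partially hyperbolic diffeomorphisms, to a non-transitive structurally stable diffeomorphism.
\end{corollary}

By results of Smale and Shub \cite{Sh}, any diffeomorphism can be made structurally stable by a $C^0$-small isotopy, but that isotopy need not preserve partial hyperbolicity. The closest earlier results concern two families with neutral center in dimension $3$. Bonatti and Guelman \cite{BG} built partially hyperbolic Axiom A diffeomorphisms with one attractor and one repeller out of transitive Anosov flows. Shi \cite{Shi} obtained such diffeomorphisms as $C^1$-small perturbations of the partially hyperbolic automorphisms of Heisenberg nilmanifolds. Those results are more precise than Theorem~\ref{t.main} for the systems they cover. In Theorem~\ref{t.main} the center may be expanded, contracted or of mixed behavior, and it need not be tangent to a foliation.

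\subsection{Diffeomorphisms of $\TT^3$ isotopic to Anosov}

Potrie \cite{P} asked whether every partially hyperbolic diffeomorphism of $\TT^3$ isotopic to an Anosov automorphism is transitive; see also the survey \cite{HP}. Several results point in that direction. Ma\~n\'e's examples \cite{M} are robustly transitive. The volume preserving $C^2$ systems in these classes are ergodic \cite{GS}. Robust transitivity also holds under a lower bound on the center-unstable Jacobian \cite{RUY}. Nevertheless the answer is negative.

\begin{mainthm}\label{t.torus}
Let $A\in GL(3,\ZZ)$ be hyperbolic, with real eigenvalues satisfying
$$\kappa_3|\lambda_1|\leq\min\{1,|\lambda_2|\}\quad\text{and}\quad\kappa_3\max\{1,|\lambda_2|\}\leq|\lambda_3|.$$
Then $A$ is joined, by a path of smooth absolutely partially hyperbolic diffeomorphisms of $\TT^3$, to a structurally stable diffeomorphism $f$ with a trapping region. No diffeomorphism $C^1$-close to $f$ is transitive, and none has a minimal strong stable or strong unstable foliation.
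\end{mainthm}

The hypothesis holds for all large powers of any hyperbolic matrix in $GL(3,\ZZ)$ whose eigenvalues have three distinct moduli.

\subsection{Anosov flows composed with Dehn twists}

Let $\{Y_t\}$ be an Anosov flow on $M$, with strong bundles $E^{ss}_Y,E^{uu}_Y$ and weak bundles $E^{cs}_Y,E^{cu}_Y$.

\begin{definition}
A diffeomorphism $\Psi$ of $M$ \emph{preserves the transversality} of $Y$ if $D\Psi(E^{uu}_Y)\pitchfork E^{cs}_Y$ and $D\Psi(E^{cu}_Y)\pitchfork E^{ss}_Y$.
\end{definition}

Composing such a diffeomorphism with a long time map of the flow gives a partially hyperbolic diffeomorphism. This construction started in \cite{BPP,BGP}. Bonatti and Zhang \cite{BZ} made it available for every non-transitive Anosov flow on an oriented $3$-manifold, by finding the required Dehn twists along transverse tori. It was then formalized and extended in \cite{BGHP}. The flow time can be increased without changing the isotopy class, so in this setting we need no iterate.

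\begin{mainthm}\label{t.flow}
If $\Psi$ preserves the transversality of an Anosov flow, then $\Psi$ is isotopic to an absolutely partially hyperbolic diffeomorphism which is structurally stable and has a trapping region.
\end{mainthm}

Let $S$ be a closed oriented hyperbolic surface. A mapping class $\varphi$ of $S$ induces, by its normalized differential, a mapping class $\iota(\varphi)$ of $T^1S$. By \cite[Section 3, Remark 3.2]{BGHP}, the class $\iota(\varphi)$ contains a diffeomorphism preserving the transversality of the geodesic flow. Theorem~\ref{t.flow} therefore gives:

\begin{corollary}\label{c.surface}
For every mapping class $\varphi$ of $S$, the class $\iota(\varphi)$ contains an absolutely partially hyperbolic diffeomorphism which is structurally stable and is not chain recurrent.
\end{corollary}

The last question of \cite[Section 1.4]{BGHP} asks whether, for $\varphi$ pseudo-Anosov, every absolutely partially hyperbolic diffeomorphism in $\iota(\varphi)$ is transitive, or at least chain recurrent. By Corollary~\ref{c.surface} this fails for every $\varphi$.

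\subsection{The method}

As in \cite{BZ}, we compose our map with a twist. There, one finds coordinates in which the invariant foliations stay in separate constant cones, so that translations of any size preserve their transversality. A twist made of such translations is then composed with a map having very strong domination.

We get our coordinates by passing to a small scale, where the splitting is almost constant, and our twist translates along the center. Since the twist depends on $G$, we cannot fix it first and increase the domination afterwards, as is done in \cite{BZ}. Instead we bound its center derivative in terms of that of $G$, with constants depending only on $d$.

The trapping region is a thin neighborhood of a finite family of small caps. These are hypersurfaces which are flat in the stable direction and parabolic in the unstable direction. Their images under $G$ are almost flat, and the twist pushes each image onto an upper envelope of caps. To do so continuously, and without changing the order along the center, we must decide for each cap which images pass above it. A general position argument (Section~\ref{s.caps}) lets us make this decision by means of a graph that avoids all the images (Section~\ref{s.graph}).

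\begin{Remark}
We do not know whether Theorem~\ref{t.main} holds for every partially hyperbolic $G$ with orientable one-dimensional center. In particular, an Anosov automorphism of $\TT^3$ with small gaps between its eigenvalues is covered by Theorem~\ref{t.torus} only after taking a power.
\end{Remark}

\section{Preliminary: cones, the local lemma and small scale coordinates}

\subsection{Cones and hyperbolicity}

We use the cone criterion (see \cite[Appendix B]{BDV}). If a continuous cone field over a compact invariant set is mapped strictly into itself, then there is a dominated splitting whose stronger bundle lies in the cones and whose weaker bundle meets them only at $0$.

\begin{lemma}\label{l.cones}
Let $Z$ be a compact invariant set of a diffeomorphism $f$. Let $T_ZM=E_1\oplus E_2$ be a continuous splitting, not necessarily invariant, with continuous Euclidean norms on $E_1$ and $E_2$. Put $\|v\|=\max\{|v_1|,|v_2|\}$. Let $\alpha\colon Z\to(0,\infty)$ be continuous, and assume that at each $x\in Z$:
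\begin{itemize}
\item the block $E_2\to E_2$ of $Df(x)$ expands every vector by at least $5\alpha(x)$;
\item the three other blocks have norm at most $\alpha(x)$.
\end{itemize}
Then there is a continuous invariant splitting $E_1'\oplus E_2'$, with the same dimensions, such that $\|Df(v)\|\leq2\alpha(x)\|v\|$ on $E_1'(x)$ and $\|Df(v)\|\geq4\alpha(x)\|v\|$ on $E_2'(x)$.
\end{lemma}

\begin{proof}
Let $w=Df(v)$. If $|v_1|\leq|v_2|$, then $|w_2|\geq4\alpha|v_2|$ and $|w_1|\leq2\alpha|v_2|$. So the cone criterion applies to $\{|v_1|\leq|v_2|\}$, and gives the splitting and the estimate on $E_2'$. If $0\neq v\in E_1'$, then $w$ is outside the cone, so $\|w\|=|w_1|\leq2\alpha\|v\|$.
\end{proof}

\begin{Remark}\label{r.two}
Suppose that $f$ has dominated splittings $E^{cs}_f\oplus E^u_f$ and $E^s_f\oplus E^{cu}_f$ on $M$, with $E^u_f$ uniformly expanded, $E^s_f$ uniformly contracted, and $\dim E^s_f+\dim E^u_f=d-1$. Vectors outside $E^{cs}_f$ grow under forward iteration, so $E^s_f\subset E^{cs}_f$. Likewise $E^u_f\subset E^{cu}_f$. Thus $f$ is partially hyperbolic, with center $E^{cs}_f\cap E^{cu}_f$.
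\end{Remark}

We also recall that a diffeomorphism whose chain recurrent set is hyperbolic satisfies Axiom A \cite{FS}. Axiom A and the strong transversality condition together imply $C^1$ structural stability \cite{R}.

\subsection{The Lov\'asz local lemma}

\begin{theorem}[see {\cite[Chapter 5]{AS}}]\label{t.LLL}
Consider finitely many independent random variables and finitely many events, each of probability at most $p$. Assume that each event is determined by a specified set of the variables, and that each of these sets meets at most $D$ of the others. If $ep(D+1)\leq1$, then with positive probability none of the events occurs.
\end{theorem}

\subsection{Coordinates in which the splitting is almost constant}\label{ss.charts}

From here to the end of Section~\ref{s.twist} we fix a $\kappa$-strong diffeomorphism $G$ with orientable center, and a metric as in Definition~\ref{d.strong}. The value of $\kappa$ is chosen in (\ref{e.constants}). We may assume that the three bundles are orthogonal. Let $e^c$ be a continuous unit vector field spanning $E^c$. Then $DG(e^c)=\sigma\lambda e^c$ for a constant sign $\sigma=\pm1$. We put
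$$\Lambda(x)=\max\{1,\lambda(x)\}.$$

Choose smooth vector fields $X^\nu$, $\nu\geq 1$, converging uniformly to $e^c$. Then choose numbers $\eps_\nu>0$ such that $\eps_\nu\to0$ and $\eps_\nu\|X^\nu\|_{C^1}\to0$. We drop the index and write $X$ and $\eps$, and we denote by $X_t$ the flow of $X$.

\emph{All statements below are meant for $\nu$ large. The symbol $o(1)$ denotes a quantity which tends to $0$ as $\nu\to\infty$, uniformly in the points and indices involved. ``Bounded'' means bounded independently of $\nu$; the bound may depend on $G$.}

Let $\exp$ be the exponential map of an auxiliary smooth metric. For $x\in M$ define
$$\psi_x(s,c,u)=X_{\eps c}\big(\exp_x(\eps(s+u))\big),\qquad(s,c,u)\in E^s(x)\times\RR\times E^u(x).$$
We identify $(s,c,u)$ with $s+ce^c(x)+u\in T_xM$. In these coordinates $X_{\eps t}$ is exactly the translation $c\mapsto c+t$.

\begin{lemma}\label{l.charts}
For each fixed $R>0$, the following holds on the balls of radius $R$ centered at $0$.
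\begin{enumerate}
\item The map $\psi_x$ is an embedding whose image contains the ball of radius $\eps R/2$ around $x$, and
$$\dist(\psi_x(v),\psi_x(w))=\eps(1+o(1))|v-w|.$$
\item If $y=\psi_x(v)$ with $|v|\leq R$, then $\psi_x^{-1}\circ\psi_y$ is $o(1)$-close in the $C^1$ topology to a map
$$(s,c,u)\mapsto v+(O^ss,c,O^uu),$$
where $O^s$ and $O^u$ are linear isometries.
\item The map $\psi_x^{-1}\circ G^{-1}\circ\psi_{G(x)}$ is $o(1)$-close in the $C^1$ topology to $DG(x)^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work in a fixed finite atlas. Gronwall's inequality gives $DX_{\eps c}=Id+o(1)$ for bounded $c$. Also $X=e^c(x)+o(1)$ at points within distance $O(\eps)$ of $x$. So on bounded sets $\eps^{-1}D\psi_x$ is $o(1)$-close to the constant linear map $(s,c,u)\mapsto s+ce^c(x)+u$. The three items follow from this and from the uniform continuity of the bundles, of the metric and of $DG^{-1}$.
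\end{proof}

\section{Twists along the center and proof of Theorem~\ref{t.main}}

In this section we determine a class of twists which preserve partial hyperbolicity. We then reduce Theorem~\ref{t.main} to the existence of one such twist having a trapping region.

\subsection{Twists which preserve partial hyperbolicity}

For a function $a$ on $M$ we write $\partial a=\eps\,da(X)$. This is the derivative of $a$ with respect to $c$ in any chart $\psi_x$.

\begin{definition}
Let $a=a_\nu$ be smooth functions on $M$ such that $|a|$ and $\eps\|da\|$ are bounded. The \emph{twist along the center} given by $a$ is the family of maps
$$\Phi_t(y)=X_{t\eps a(y)}(y),\qquad t\in[0,1].$$
Its \emph{multiplier} is the function $m(x)=\lambda(x)\big(1+\partial a(G(x))\big)$.
\end{definition}

\begin{proposition}\label{p.PH}
Let $K\geq1$ and $\kappa\geq11K$. Consider a twist along the center whose multiplier satisfies
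\begin{equation}\label{e.multiplier}
\frac{\lambda(x)}{K\Lambda(G(x))}\leq m(x)\leq K\Lambda(x)\qquad\text{for all }x\in M.
\end{equation}
Then each $\Phi_t$ is a diffeomorphism, and $f_t=\Phi_t\circ G$ is partially hyperbolic with the same dimensions as $G$. It is absolutely partially hyperbolic if $G$ is uniformly $\kappa$-strong. Moreover, let $Z$ be a compact $f_1$-invariant set.
\begin{itemize}
\item If $m(x)\Lambda(G(x))/\Lambda(x)\leq\frac14$ on $Z$, then $Z$ is hyperbolic of stable dimension $\dim E^s+1$.
\item If $m\geq4$ on $Z$, then $Z$ is hyperbolic of stable dimension $\dim E^s$.
\end{itemize}
\end{proposition}

\begin{proof}
In a fixed finite atlas we have
$$D\Phi_t=Id+t\,e^c\otimes\eps\,da+o(1).$$
By (\ref{e.multiplier}), $1+t\partial a$ is positive and bounded away from $0$. So $\Phi_t$ is a local diffeomorphism homotopic to the identity, hence a diffeomorphism.

Write $Df_t(x)$ in blocks, using the splitting $E^s\oplus E^c\oplus E^u$ of $G$ at $x$ and at $f_t(x)$. Up to isometries and errors $o(1)$, the diagonal blocks are
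$$DG|_{E^s(x)},\qquad m_t(x)=(1-t)\lambda(x)+t\,m(x),\qquad DG|_{E^u(x)}.$$
The blocks $E^s\to E^c$ and $E^u\to E^c$ are bounded, and the four remaining blocks are $o(1)$. Since both $\lambda$ and $m$ satisfy (\ref{e.multiplier}), so does $m_t$.

Let $w$ be one of the functions $1$ and $\Lambda$, and multiply the norm on $E^c(x)$ by $\eta w(x)$, where $\eta>0$ is a constant. The center block becomes $m_t(x)w(G(x))/w(x)+o(1)$, and all off-diagonal blocks become $O(\eta)+o(1)$. The diagonal blocks and their inverses are bounded independently of $\eta$. Thus, taking $\eta$ small and then $\nu$ large, we make $Df_t$ and its inverse as close as we wish to the block diagonal map and its inverse. We apply Lemma~\ref{l.cones} four times.

First take the map $f_t$, with $w=1$, $E_1=E^s\oplus E^c$, $E_2=E^u$ and $\alpha=2K\Lambda$. The hypotheses hold because $\mu^s$ and $m_t$ are at most $K\Lambda$, while $\mu^u\geq11K\Lambda$. We get a dominated splitting with a uniformly expanded bundle of dimension $\dim E^u$.

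Next take $f_t^{-1}$, with $w=\Lambda$, $E_1=E^c\oplus E^u$, $E_2=E^s$ and $\alpha(f_t(x))=2K/\min\{1,\lambda(x)\}$. The hypotheses hold because
$$m_t(x)\frac{\Lambda(G(x))}{\Lambda(x)}\geq\frac{\lambda(x)}{K\Lambda(x)}=\frac{\min\{1,\lambda(x)\}}K\geq11\mu^s(x).$$
We get a dominated splitting with a uniformly contracted bundle of dimension $\dim E^s$. By Remark~\ref{r.two}, $f_t$ is partially hyperbolic. If $G$ is uniformly $\kappa$-strong, we may replace $\alpha$ by its maximum in both applications. The rates given by Lemma~\ref{l.cones} are then constant, so $f_t$ is absolutely partially hyperbolic.

For the assertions on $Z$ we take $\alpha=\frac13$, which gives the rates $\frac23$ and $\frac43$. In the first case we use $f_1$, with $w=\Lambda$, $E_1=E^s\oplus E^c$ and $E_2=E^u$. In the second we use $f_1^{-1}$, with $w=1$, $E_1=E^c\oplus E^u$ and $E_2=E^s$.
\end{proof}

\subsection{A twist with a trapping region, and proof of Theorem~\ref{t.main}}

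\begin{theorem}\label{t.twist}
There are constants $K\geq1$ and $\kappa_d\geq11K$, depending only on $d$, with the following property. If $G$ is $\kappa_d$-strong, then there is a twist along the center satisfying (\ref{e.multiplier}) such that $f=\Phi_1\circ G$ has a trapping region $U$, and
\begin{itemize}
\item $m(x)\Lambda(G(x))/\Lambda(x)\leq\frac14$ whenever $x\in\overline U$;
\item $m(x)\geq4$ whenever $f(x)\notin U$.
\end{itemize}
\end{theorem}

Sections~\ref{s.caps} to~\ref{s.twist} prove this theorem. We first use it to conclude.

\begin{proof}[Proof of Theorem~\ref{t.main}]
Take the twist given by Theorem~\ref{t.twist}, for one large $\nu$. It moves points by $O(\eps)$. The first two items follow from Proposition~\ref{p.PH}, with $Z=\cA$ and $Z=\cR$. The chain recurrent set lies in $\cA\cup\cR$, so $f$ satisfies Axiom A.

At a point of the hyperbolic set $\cR$, the stable and unstable manifolds are transverse. If $x\notin\cR$, its forward orbit converges to $\cA$, so $W^s(x)$ has dimension $\dim E^s+1$. Vectors outside $E^{cs}_f$ grow under forward iteration, so $T_xW^s(x)=E^{cs}_f(x)$. On the other hand $W^u(x)$ contains the strong unstable leaf of $x$, which is tangent to $E^u_f$. This proves the strong transversality condition, and structural stability follows.
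\end{proof}

\section{Existence of a family of caps in general position}\label{s.caps}

The \emph{cap with summit $p\in M$} is the hypersurface
$$\psi_p\big(\{(s,c,u):\ |s|<4,\ |u|<4,\ c=-|u|^2\}\big).$$
Suppose that $p=\psi_q(s_0,\gamma_0,u_0)$. By Lemma~\ref{l.charts}, the trace of this cap on the slice $\{u=0\}$ of the chart $\psi_q$ is almost horizontal, at height $\gamma_0-|u_0|^2$. We want a dense enough family of caps in which $d$ neighboring traces are never at almost the same height. We get it by shifting the summits along $X$. This is similar to the use of weights to remove degeneracies from Delaunay triangulations \cite{CDEFT}.

\begin{proposition}\label{p.caps}
There is $\tau\in(0,1]$, depending only on $d$, and for each large $\nu$ there is a finite family $\{p_j\}$ of points of $M$, with the following properties.
\begin{enumerate}
\item Every $y\in M$ can be written as $\psi_{p_j}(s,c,u)$ for some $j$, with $|s|,|u|\leq\frac{11}{10}$ and $\frac12\leq c\leq\frac92$.
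\item For each fixed $R$, the following holds when $\nu$ is large. Let $q\in M$, and let $I$ be a set of $d$ indices such that, for all $j,j'\in I$,
$$p_j=\psi_q(s_j,\gamma_j,u_j),\quad|(s_j,\gamma_j,u_j)|\leq R,\quad|u_j|\leq5,\quad|s_j-s_{j'}|\leq11d.$$
Then two of the numbers $\gamma_j-|u_j|^2$, $j\in I$, differ by at least $\tau$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\{z_j\}$ be a maximal $\eps$-separated subset of $M$. We set $p_j=X_{\eps\omega_j}(z_j)$, where the $\omega_j$ are independent and uniformly distributed in $[0,1]$.

Item (1) holds for every choice of the $\omega_j$. Indeed, some $z_j$ is within distance $\eps$ of $\psi_y(0,-3,0)$. By Lemma~\ref{l.charts}, the coordinates of $y$ in the chart $\psi_{p_j}$ then satisfy $|s|,|u|\leq1+o(1)$ and $1-o(1)\leq c\leq4+o(1)$.

Put $R_0=11d+40$. Call a set $I$ of $d$ indices \emph{close} if the points $z_j$, $j\in I$, are pairwise within distance $R_0\eps$. By Lemma~\ref{l.charts}(1) and a volume count, a ball of radius $R_0\eps$ contains at most $N=(8R_0+1)^d$ of the points $z_j$. So a close set meets at most $dN^{d-1}$ close sets, itself included.

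For each close set $I$, choose one point $z_I$ among the $z_j$, $j\in I$. Write $p_j=\psi_{z_I}(\tilde s_j,\tilde\gamma_j,\tilde u_j)$ for $j\in I$. The vectors $\tilde u_j$ and the numbers $\tilde\gamma_j-\omega_j$ are not random. As $d\geq\dim E^u+2$, we can fix real numbers $b_j$, $j\in I$, with
$$\sum b_j=0,\qquad\sum b_j\tilde u_j=0,\qquad\max|b_j|=1.$$
Put $S_I=\sum b_j(\tilde\gamma_j-|\tilde u_j|^2)$. The event $\{|S_I|\leq2d\tau\}$ is determined by $\{\omega_j\}_{j\in I}$. Its probability is at most $4d\tau$, because some $\omega_j$ has coefficient $\pm1$ in $S_I$. Take
$$\tau=(4e\,d^2N^{d-1})^{-1}.$$
By Theorem~\ref{t.LLL}, we can choose the $\omega_j$ so that $|S_I|>2d\tau$ for every close set $I$.

Now let $q$ and $I$ be as in (2), and suppose that the numbers $\gamma_j-|u_j|^2$ differ pairwise by less than $\tau$. Then $|\gamma_j-\gamma_{j'}|\leq26$ and $|u_j-u_{j'}|\leq10$, so $I$ is close. By Lemma~\ref{l.charts}(2), there are a number $\gamma_*$ and a vector $u_*$ such that
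$$\gamma_j-|u_j|^2=\gamma_*+\tilde\gamma_j-|\tilde u_j-u_*|^2+o(1)\qquad\text{for }j\in I.$$
Multiply by $b_j$ and sum. The terms containing $\gamma_*$ and $u_*$ cancel, so
$$|S_I|=\Big|\sum b_j(\gamma_j-|u_j|^2)\Big|+o(1)\leq d\tau+o(1).$$
This contradicts the choice of the $\omega_j$.
\end{proof}

We can now fix the constants, all of which depend only on $d$:
\begin{equation}\label{e.constants}
r_0=\frac{\tau}{16d},\qquad C_0=\frac{42d}{\tau},\qquad K=\frac{50}{r_0},\qquad\kappa=\kappa_d=11K.
\end{equation}
Note that $\kappa\geq120/r_0$ and $\kappa\geq20C_0$.

\section{Separating horizontal discs by a Lipschitz graph}\label{s.graph}

This section is elementary and involves no dynamics. Given horizontal discs in general position, we build a graph which avoids all of them. The graph stays near height $0$ over a prescribed set, and rises at a definite rate away from that set.

\begin{proposition}\label{p.graph}
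Let $E$ be a Euclidean space, let $D\subset E$ be compact and non-empty, and let $0<r\leq r_0$. Let $\{(s_j,h_j)\}_{j\in J}$ be a finite family in $E\times\RR$, and let $B_j$ be the closed ball of radius $5$ around $s_j$. Assume that, among any $d$ indices whose points $s_j$ are pairwise within distance $11d$, two have heights $h_j$ differing by at least $\tau$.

Then there is a $1$-Lipschitz function $\beta\colon E\to\RR$ such that:
\begin{enumerate}
\item $\beta\leq0$ on $D$, and $\beta\geq-4dr$ on $E$;
\item $\dist(s,D)\leq C_0(1+\beta(s))$ for every $s\in E$;
\item for each $j\in J$, either $\beta\leq h_j-2r$ on all of $B_j$, or $\beta>h_j+2r$ on all of $B_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\beta_j(s)=h_j-2r+\dist(s,B_j)$, and start with $\beta=\dist(\cdot,D)$. Suppose that some index $j$, not yet selected, satisfies $\beta(s)\leq h_j+2r$ at a point $s\in B_j$. Then we select $j$ and replace $\beta$ by $\min\{\beta,\beta_j\}$. This process stops because $J$ is finite. The final function is $1$-Lipschitz, is non-positive on $D$, and satisfies (3).

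The two lower bounds in (1) and (2) hold for $\dist(\cdot,D)$. It remains to prove them for $\beta_j$, where $j$ is a selected index. Tracing back the selection of $j$, we find distinct indices $j_1,\dots,j_n=j$ such that
\begin{align*}
e_0&:=h_{j_1}+2r\geq\dist(D,B_{j_1}),\\
e_l&:=h_{j_{l+1}}-h_{j_l}+4r\geq\dist(B_{j_l},B_{j_{l+1}})\qquad\text{for }1\leq l<n.
\end{align*}
In particular all the $e_l$ are non-negative.

\begin{claim}
Any $d-1$ consecutive terms among $e_1,\dots,e_{n-1}$ have sum at least $\tau/2$.
\end{claim}

\begin{proof}
Suppose that the sum is less than $\tau/2$, and consider the $d$ indices involved. Consecutive centers are within distance $11$, so all the centers are pairwise within distance $11d$. The heights differ pairwise by less than $\tau/2+4dr<\tau$. This contradicts the hypothesis.
\end{proof}

Let $H=e_0+\dots+e_{n-1}$. The claim gives $n\leq d(1+2H/\tau)$. Since $r\leq\tau/(16d)$, we obtain
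$$h_j-2r=H-4rn\geq\frac H2-4dr.$$
Therefore $\beta_j(s)\geq\dist(s,B_j)+H/2-4dr$, which proves (1). Following the chain of balls from $B_j$ to $D$, we get
$$\dist(s,D)\leq\dist(s,B_j)+H+10n\leq\dist(s,B_j)+\frac{21d}{\tau}H+10d.$$
As $4dr\leq\frac14$, the right-hand side is at most $C_0(1+\beta_j(s))$. This proves (2).
\end{proof}

\section{Pushing onto the caps: proof of Theorem~\ref{t.twist}}\label{s.twist}

Let $\{p_j\}$ be given by Proposition~\ref{p.caps}. We define two positive continuous functions on $M$, independent of $\nu$:
$$r(x)=\frac{r_0}{\Lambda(x)}\quad\text{and}\quad L(x)=\frac{40}{r(x)}.$$
The trapping region will be $U=\bigcup_jU_j$, where
$$U_j=\psi_{p_j}\big(\{|s|<4,\ |u|<4,\ \big|c+|u|^2\big|<r(p_j)\}\big).$$
We denote by $V\subset U$ the open set defined in the same way with $r(p_j)/2$ in place of $r(p_j)$.

\subsection{The displacement associated with one cap}

Fix an index $i$ and let $q=G^{-1}(p_i)$. In this subsection $\lambda,\Lambda,r,L,\mu^s,\mu^u$ denote the values of these functions at $q$. We write $A^s$ and $A^u$ for the restrictions of $DG(q)$ to $E^s(q)$ and $E^u(q)$. Consider the box
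$$Q_i=\psi_{p_i}(\{|s|<10,\ |c|<10,\ |u|<10\}).$$
For $y=\psi_{p_i}(s,c,u)\in Q_i$, define $(s',c',u')$ by $G^{-1}(y)=\psi_q(s',\sigma c',u')$. By Lemma~\ref{l.charts}(3) we have, in the $C^1$ topology,
\begin{equation}\label{e.primes}
s'=(A^s)^{-1}s+o(1),\qquad c'=c/\lambda+o(1),\qquad u'=(A^u)^{-1}u+o(1).
\end{equation}
In particular $|(s',c',u')|\leq R_1$, where $R_1$ is independent of $i$ and $\nu$.

Let $J$ be the set of indices $j$ such that $p_j=\psi_q(s_j,\gamma_j,u_j)$ with $|(s_j,\gamma_j,u_j)|\leq R_1+20$ and $|u_j|\leq5$. Put
$$h_j=\sigma(\gamma_j-|u_j|^2)\quad\text{and}\quad D=\{v\in E^s(q):|A^sv|\leq2\}.$$
By Proposition~\ref{p.caps}(2), we can apply Proposition~\ref{p.graph} to these data. Let $\beta_i\colon E^s(q)\to\RR$ be the resulting function. On $Q_i$ we define
$$\Delta_i=\beta_i(s')-c',\qquad P_i=L\max\{\Delta_i,0\},\qquad F_i=-c-|u|^2-P_i.$$
Where $\Delta_i\leq0$, the number $F_i(y)$ is the translation in $c$ which takes $y$ to the paraboloid $c=-|u|^2$. The term $P_i$ is a penalty for the points whose preimage lies below the graph of $\beta_i$.

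\begin{lemma}\label{l.box}
We have $F_i\leq1$ on $Q_i$. If $F_i(y)\geq-7$, then $|s|\leq3$, $|c|\leq8$, $|u|\leq3$ and $P_i(y)\leq15$.
\end{lemma}

\begin{proof}
We have $\beta_i\geq-4dr\geq-1/(4\lambda)$ and $L\geq2\lambda$. By (\ref{e.primes}), this gives $P_i\geq2\lambda\Delta_i\geq-2c-1$. As also $P_i\geq0$, we get
$$F_i\leq1-|c|-|u|^2.$$
Assume that $F_i(y)\geq-7$. Then $|c|\leq8$, $|u|\leq3$ and $P_i(y)\leq7-c\leq15$. Hence $\beta_i(s')\leq c'+15/L\leq8/\lambda+1$. Proposition~\ref{p.graph}(2) now gives
$$|A^ss'|\leq2+\mu^s\dist(s',D)\leq2+\mu^sC_0\Big(2+\frac8\lambda\Big)\leq2+\frac{10C_0}{\kappa}\leq\frac52.$$
So $|s|\leq3$ by (\ref{e.primes}).
\end{proof}

The next lemma says that a point of $G(\overline U)$ has either no penalty or a very large one.

\begin{lemma}\label{l.gap}
If $y\in Q_i\cap G(\overline U)$ and $F_i(y)\geq-7$, then $\Delta_i(y)<0$.
\end{lemma}

\begin{proof}
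By Lemma~\ref{l.box} and (\ref{e.primes}),
$$|u'|\leq\frac3{\mu^u}+o(1)\leq\frac{3}{\kappa\Lambda}+o(1)\leq\frac r{40}+o(1).$$
Choose $j$ with $G^{-1}(y)\in\overline{U_j}$. By Lemma~\ref{l.charts}, we have $p_j=\psi_q(s_j,\gamma_j,u_j)$ with $|(s_j,\gamma_j,u_j)|\leq R_1+20$. Hence $r(p_j)=r+o(1)$, and
\begin{gather*}
|s'-s_j|\leq4+o(1),\qquad|u'-u_j|\leq4+o(1),\\
\big|\sigma c'-\gamma_j+|u'-u_j|^2\big|\leq r+o(1).
\end{gather*}
Thus $j\in J$ and $s'\in B_j$. Moreover $\big||u'-u_j|^2-|u_j|^2\big|\leq10|u'|$, so
$$|c'-h_j|\leq r+\frac r4+o(1)\leq\frac{3r}2.$$
If $\beta_i(s')>h_j+2r$, then $P_i(y)\geq Lr/2=20$, which contradicts Lemma~\ref{l.box}. By Proposition~\ref{p.graph}(3), we conclude that $\beta_i(s')\leq h_j-2r<c'$.
\end{proof}

\begin{corollary}\label{c.proper}
The set $\overline U$ is not the whole manifold.
\end{corollary}

\begin{proof}
Consider the points $\psi_{p_i}(0,c,0)$. By Proposition~\ref{p.graph}(1) and (\ref{e.primes}), $\Delta_i$ is positive at $c=-1$ and negative at $c=1$. At an intermediate point $y$ we have $\Delta_i(y)=0$ and $F_i(y)\geq-1$. By Lemma~\ref{l.gap}, $y\notin G(\overline U)$.
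\end{proof}

\subsection{The upper envelope}

We now let $i$ vary, and define
$$F(y)=\max\{F_i(y):\ y\in Q_i\}.$$
An index attaining this maximum is called \emph{active} at $y$. We also put
$$\ell(y)=\frac{L(G^{-1}(y))}{\lambda(G^{-1}(y))}\quad\text{and}\quad W=\{y\in M:\ X_{\eps F(y)}(y)\notin V\}.$$

\begin{lemma}\label{l.envelope}
The function $F$ is Lipschitz, $-6\leq F\leq1$, and $\eps\|dF\|$ is bounded. The set $W$ is compact and disjoint from $G(\overline U)$. Moreover, almost everywhere,
\begin{itemize}
\item $0\leq1+\partial F\leq\ell+o(1)$ on $M$;
\item $1+\partial F=0$ on a neighborhood of $G(\overline U)$;
\item $1+\partial F=\ell+o(1)$ on a neighborhood of $W$.
\end{itemize}
\end{lemma}

\begin{proof}
Given $y$, take an index $i$ as in Proposition~\ref{p.caps}(1). By (\ref{e.primes}) we have $s'\in D$ and $c'>0$, so $P_i(y)=0$. Hence $F_i(y)\geq-\frac92-(\frac{11}{10})^2>-6$. Together with Lemma~\ref{l.box}, this gives $-6\leq F\leq1$.

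By Lemma~\ref{l.box}, each set $\{F_i\geq-7\}$ is a compact subset of $Q_i$. It follows that, near any point $y$, the function $F$ is the maximum of the $F_i$ over the indices active at $y$. The $F_i$ have bounded Lipschitz constants in their charts. So $F$ is Lipschitz, $\eps\|dF\|$ is bounded, and $W$ is compact.

At almost every $y$, the function $F$ and all the $F_i$ defined there are differentiable. For an active index we then have $dF(y)=dF_i(y)$, because $F-F_i$ has a minimum at $y$. If $\Delta_i(y)\leq0$, then $P_i$ has a minimum at $y$, so $1+\partial F_i(y)=0$. If $\Delta_i(y)>0$, then
$$1+\partial F_i(y)=-\partial P_i(y)=\ell(y)+o(1),$$
by (\ref{e.primes}) and because $\beta_i$ is $1$-Lipschitz. This proves the first item.

Let $y$ be any point. If an index $i$ is active at $y$ and $\Delta_i(y)\leq0$, then
$$X_{\eps F(y)}(y)=\psi_{p_i}(s,-|u|^2,u)\quad\text{with }|s|,|u|\leq3,$$
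so $y\notin W$. Thus at a point of $W$ all active indices have $\Delta_i>0$. At a point of $G(\overline U)$ they all have $\Delta_i<0$, by Lemma~\ref{l.gap}. So the two sets are disjoint. Both strict inequalities persist at nearby points, which gives the last two items.
\end{proof}

\subsection{Smoothing the envelope: end of the proof of Theorem~\ref{t.twist}}

The map $y\mapsto X_{\eps F(y)}(y)$ sends $G(\overline U)$ into $V$, but it is only Lipschitz and it collapses some arcs. We correct these two defects in turn.

For each $\nu$, mollify $F$ in a finite atlas and patch the results with a partition of unity. As the mollification radius tends to $0$, the result converges uniformly to $F$. Its differential differs by a uniformly small term from a local average of $dF$, and its derivative along $X$ from a local average of $dF(X)$. The sets $G(\overline U)$ and $W$ are compact and $\ell$ is continuous. So a small enough radius gives a smooth function $\tilde F=F+o(1)$, with $\eps\|d\tilde F\|$ bounded, such that
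\begin{equation}\label{e.smooth}
\begin{aligned}
-o(1)\leq1+\partial\tilde F&\leq\ell+o(1)&&\text{on }M,\\
1+\partial\tilde F&=o(1)&&\text{on }G(\overline U),\\
1+\partial\tilde F&=\ell+o(1)&&\text{on }W.
\end{aligned}
\end{equation}

Fix a smooth function $\rho$ on $M$, independent of $\nu$, with $r/40\leq\rho\leq r/20$. Our twist is the one given by
$$a=(1-\rho)\tilde F.$$
Since $\partial\rho=o(1)$, we have $1+\partial a=\rho+(1-\rho)(1+\partial\tilde F)+o(1)$. Writing $y=G(x)$, the multiplier is therefore
\begin{equation}\label{e.m}
m(x)=\rho(y)\lambda(x)+(1-\rho(y))\,\lambda(x)\big(1+\partial\tilde F(y)\big)+o(1).
\end{equation}
Recall that $\lambda(x)\ell(y)=L(x)\geq\lambda(x)$. So (\ref{e.smooth}) and (\ref{e.m}) give
$$\frac{r_0\,\lambda(x)}{40\,\Lambda(y)}-o(1)\leq m(x)\leq\frac{40\,\Lambda(x)}{r_0}+o(1).$$
As $K=50/r_0$, this proves (\ref{e.multiplier}).

\begin{claim}\label{c.trap}
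If $y\notin W$, then $\Phi_1(y)\in U$.
\end{claim}

\begin{proof}
For some $j$ we have $X_{\eps F(y)}(y)=\psi_{p_j}(s,c,u)$, with $|s|,|u|<4$ and $\big|c+|u|^2\big|<r(p_j)/2$. The point $\Phi_1(y)$ is obtained from it by adding $a(y)-F(y)$ to the coordinate $c$. Since $r(y)=r(p_j)+o(1)$,
$$|a(y)-F(y)|\leq6\rho(y)+o(1)\leq\tfrac3{10}r(p_j)+o(1)<\tfrac12r(p_j).$$
Hence $\Phi_1(y)\in U_j$.
\end{proof}

The set $G(\overline U)$ is disjoint from $W$, so the claim gives $f(\overline U)\subset U$. By Corollary~\ref{c.proper}, $U$ is a trapping region.

If $x\in\overline U$, then $m(x)=\rho(y)\lambda(x)+o(1)$ by (\ref{e.smooth}) and (\ref{e.m}). Thus
$$m(x)\frac{\Lambda(y)}{\Lambda(x)}\leq\frac{r_0}{20}+o(1)\leq\frac14.$$
If $f(x)\notin U$, then $y\in W$ by Claim~\ref{c.trap}, so $m(x)\geq(1-\rho(y))L(x)-o(1)\geq4$. This completes the proof of Theorem~\ref{t.twist}, and with it that of Theorem~\ref{t.main}.\qed

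\section{Anosov automorphisms, Anosov flows and trapping regions}

\subsection{Automorphisms of $\TT^3$ and proof of Theorem~\ref{t.torus}}

For a flat metric and the splitting into eigendirections, $A$ is uniformly $\kappa_3$-strong, and its center bundle is orientable. Theorem~\ref{t.main} gives the path $\Phi_t\circ A$, the diffeomorphism $f$ and its trapping region $U$.

Let $g$ be $C^1$-close to $f$. Then $g$ is partially hyperbolic and $U$ is a trapping region of $g$, so $g$ is not transitive. Let $x$ belong to the attractor of $g$, and let $y$ lie in the strong unstable leaf of $x$. For all large $n$ the point $g^{-n}(y)$ is close to the attractor, so it lies in $U$. Hence $y$ belongs to the attractor. The attractor is thus a non-empty proper compact union of strong unstable leaves, and that foliation is not minimal. The same argument applies to the repeller and the strong stable foliation.\qed

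\subsection{Long time maps of Anosov flows and proof of Theorem~\ref{t.flow}}

Let $\Psi$ preserve the transversality of the Anosov flow $\{Y_t\}$, and put
$$G_T=Y_T\circ\Psi\circ Y_T.$$
This diffeomorphism is isotopic to $\Psi$. So Theorem~\ref{t.flow} follows from Theorem~\ref{t.main} and the next proposition, which is a quantitative form of the criterion used in \cite{BPP,BZ,BGHP}.

\begin{proposition}
Given $\kappa>1$, for all large $T$ the diffeomorphism $G_T$ is uniformly $\kappa$-strong and has an orientable center bundle.
\end{proposition}

\begin{proof}
Use a metric for which the splitting of the flow is orthogonal, and write $v=v^{cs}+v^u$ according to $E^{cs}_Y\oplus E^{uu}_Y$. There are $C\geq1$ and $b>0$ such that, for all $T\geq0$:
\begin{itemize}
\item $DY_T$ has norm at most $C$ on $E^{cs}_Y$, and expands $E^{uu}_Y$ by at least $e^{bT}/C$;
\item $\|D\Psi\|\leq C$, and $|(D\Psi(w))^u|\geq|w|/C$ for every $w\in E^{uu}_Y$.
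\end{itemize}
For a vector $v$, put $w=DY_T(v)$ and $z=DG_T(v)$. Then
$$|z^{cs}|\leq C^2\big(|w^u|+C|v^{cs}|\big)\quad\text{and}\quad|z^u|\geq\frac{e^{bT}}C\Big(\frac{|w^u|}C-C^2|v^{cs}|\Big).$$
For large $T$ we deduce that
\begin{equation}\label{e.flow}
|w^u|\geq2C^3|v^{cs}|\quad\Longrightarrow\quad|z^u|\geq\frac{e^{bT}}{2C^2}|w^u|\geq2|z^{cs}|.
\end{equation}

For large $T$, every vector of the cone $\{|v^{cs}|\leq|v^u|\}$ satisfies the hypothesis of (\ref{e.flow}). So this cone is mapped strictly into itself, and its vectors are expanded by a factor which tends uniformly to infinity with $T$. We get a dominated splitting $E^{cs}\oplus E^u$ for $G_T$.

If $0\neq v\in E^{cs}$, then $z$ is outside the cone. By (\ref{e.flow}) we must have $|w^u|<2C^3|v^{cs}|$, and therefore $|z|\leq2|z^{cs}|\leq6C^5|v|$. Thus $DG_T$ is bounded on $E^{cs}$, independently of $T$.

The same argument applies to $G_T^{-1}$, with the corresponding cone around $E^{ss}_Y$. By Remark~\ref{r.two}, $G_T$ is partially hyperbolic. Its center derivative stays in a compact subset of $(0,\infty)$ independent of $T$, while $\mu^s\to0$ and $\mu^u\to\infty$ uniformly. So $G_T$ is uniformly $\kappa$-strong for large $T$.

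Finally, every vector of $E^{ss}_Y\oplus E^{uu}_Y$ lies in one of the two cones, whereas the center bundle of $G_T$ meets them only at $0$. The center bundle is therefore transverse to $E^{ss}_Y\oplus E^{uu}_Y$, and the direction of the flow orients it.
\end{proof}

\end{document}
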